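\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}
\newtheorem{claim}[thm]{Claim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\vE}{\mathsf{E}}
\newcommand{\vT}{\mathsf{T}}
\newcommand{\vD}{\mathsf{D}}
\newcommand{\NL}{\mathrm{NL}}
\title[Jumping loci and integral points]{On the Mordell--Weil jumping loci
and the integral points of elliptic curves over function fields of
characteristic $p\geq 5$}
\author{Claude}
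\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study the locus on which the Mordell--Weil rank is positive in the
family of all elliptic surfaces with a section over the projective line in
characteristic $p\geq5$. We prove that each of its components has
codimension exactly $p_g$. The proof uses $p$-descent to control
inseparable families of sections. For every sufficiently large fixed $q$,
we deduce an asymptotic formula for the number of Weierstrass equations over
$\F_q[t]$ which have an integral point. We also show that almost all elliptic
curves over $\F_q(t)$ satisfy Lang's height inequality with a constant which
tends to infinity with $q$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Noether--Lefschetz theory asks how many conditions an extra divisor class
imposes on an algebraic surface. The expected answer is the geometric genus
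$p_g$, but the true answer is often smaller. For complex elliptic surfaces
with a section over $\PP^1$, the question was studied by Cox \cite{Co}, and
the loci of higher Picard number were studied by Kloosterman \cite{Kl}.
Apart from components of reducible fibres, the extra classes on such
surfaces come from the Mordell--Weil group.

In characteristic $p$, neither Hodge theory nor generic smoothness is
available. A curve can move in a family although all the associated first
order deformations are tangent to it (cf.\ \cite{Ty}). Jumping loci of excess
dimension do occur: supersingular K3 surfaces have Picard number $22$ and
still have moduli \cite{Ar}. The first problem of this paper is whether the
jump from rank zero to positive rank behaves as expected.

\begin{prob}\label{prob:NL}
In characteristic $p$, does every component of the locus of positive
Mordell--Weil rank have codimension exactly $p_g$?
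\end{prob}

The problem has an arithmetic counterpart. There are about $T^{10}$ equations
$y^2=x^3+Ax+B$ with integers $|A|\leq T^4$ and $|B|\leq T^6$. Choosing
$x\ll T^2$, $y\ll T^3$ and $A$ first, one finds about $T^9$ of them with an
integral point. The usual heuristic says that larger points do not change the
order of magnitude.

\begin{conj}\label{conj:int}
The number of these equations which have an integral point is $\asymp T^9$.
\end{conj}

Alp\"oge \cite{Al} proved that the average number of integral points is
bounded, and Alp\"oge and Ho \cite{AH} did the same for the second moment.
For rational points, Le Boudec \cite{LB} and Laga and Thorne \cite{LT} showed
that almost no curve has a non-zero point of logarithmic height below an
explicit multiple of $\log T$. Over function fields, Hindry and Silverman
\cite{HS} and Voloch \cite{Vo} gave bounds for heights and integral points on
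an individual curve. We know of no earlier proof of the analogue of
Conjecture \ref{conj:int} over any global field.

In this paper we answer Problem \ref{prob:NL} for $p\geq5$, and we prove the
analogue of Conjecture \ref{conj:int} over $\F_q[t]$, for large $q$, as an
asymptotic formula. We fix a perfect field $k$ of characteristic $p\geq5$ and
an integer $d\geq1$, and we use the following notation.
\begin{enumerate}
\item $S_d\cong\Aff^{10d+2}_k$ is the space of pairs $s=(A,B)$ of polynomials
in $t$ with $\deg A\leq4d$ and $\deg B\leq 6d$. We also regard $A$ and $B$ as
sections of $\cO(4d)$ and $\cO(6d)$ on $\PP^1$. We write $E_s$ for the cubic
$y^2=x^3+Ax+B$ and put $\Delta=4A^3+27B^2$.
\item The pair $s$ is \emph{minimal} if $\Delta\neq0$ and there is no
geometric point of $\PP^1$ at which $A$ and $B$ vanish to orders at least $4$
and $6$. This is an open condition. The elliptic surface attached to a
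minimal pair has $p_g=d-1$.
\item $\NL_d$ is the set of points $s$ of the scheme $S_d$, closed or not,
such that $\Delta\neq0$ and $E_s(\overline{k(s)}(t))$ has an element of
infinite order.
\end{enumerate}

Our main geometric result is the following.

\begin{thm}\label{thm:NL}
\begin{enumerate}
\item The closure of any point of $\NL_d$ has codimension at least $d-1$ in
$S_d$.
\item Every minimal point of $\NL_d$ is a specialization of a point of $\NL_d$
whose closure has codimension exactly $d-1$.
\item Let $\cH_d^\circ$ be the moduli scheme of triples $(A,B,P)$ such that
the $j$-map is separable and $P$ is a section which is geometrically not
divisible by $p$. Then $\cH_d^\circ$ is a normal local complete intersection
of pure dimension $9d+3$. Its singular locus has codimension at least
$d/2+1$.
\end{enumerate}
\end{thm}

The proof is given in \S\ref{sec:NL}.

Now let $k=\F_q$. A non-zero point $P=(x,y)\in E_s(\F_q(t))$ has $x=X/e^2$ and
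$y=Y/e^3$ in lowest terms, with $e$ monic. We put
\[
m(P)=\max\{0,\tfrac12\deg x-d\},\qquad (P\cdot O)=\deg e+m(P),
\]
where $\deg x=\deg X-2\deg e$. These are the intersection numbers of $P$ with
the zero section over $t=\infty$ and over all of $\PP^1$. The same definitions
apply over any field of constants.

\begin{thm}\label{thm:height}
For every $h\geq0$, the number of $s\in S_d(\F_q)$ such that $E_s(\F_q(t))$
has a non-zero point with $(P\cdot O)\leq h$ is at most
\[
(h+2)\,7^{6d+6h+1}\,q^{9d+3}.
\]
\end{thm}

Let $\langle\ ,\ \rangle$ be the N\'eron--Tate pairing, normalized as in
\cite{Sh}.

\begin{cor}\label{cor:lang}
Let $\lambda>0$ and $q>7^{6(1+\lambda)}$. As $d\to\infty$, all but an
exponentially small proportion of the minimal $s\in S_d(\F_q)$ satisfy
$\langle P,P\rangle\geq(2\lambda-1)d$ for every non-zero
$P\in E_s(\F_q(t))$.
\end{cor}

These two statements are proved in \S\ref{sec:height}. For integral points we
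obtain the exact main term.

\begin{thm}\label{thm:int}
Suppose that $q\geq3^{33}$. The number of $(A,B)\in S_d(\F_q)$ for which
$y^2=x^3+Ax+B$ has a solution in $\F_q[t]$ is
\[
\frac{q+1}{2}\,q^{9d+2}+O_q\bigl(d^2q^{80d/9}\bigr).
\]
\end{thm}

Thus the proportion of equations with an integral point is asymptotic to
$\frac12(q+1)q^{-d}$. This is proved in \S\ref{sec:int}.

The tool which replaces Hodge theory is Manin's differential operator
\cite{Ma}. In characteristic $p$ it computes a $p$-descent; this goes back to
Voloch \cite{Vo}, Ulmer \cite{Ul} and Buium--Voloch \cite{BV}. Its use for
bounding the contact of one section with the zero section is also classical.
We apply it to a whole family of sections, differentiating in the directions
of the parameters as well as in $t$.

We do not treat $p=2,3$, and we do not prove Theorem \ref{thm:int} for small
$q$. The bound $3^{33}$ comes from B\'ezout's inequality and has not been
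optimized.

\section{Families of sections over the base $\PP^1$}\label{sec:NL}

This section contains the proof of Theorem \ref{thm:NL}. We begin by setting
aside the pairs which fail the following condition, in which a prime denotes
$\partial_t=d/dt$.

\medskip
\noindent{\bf (SJ)} $3BA'-2AB'\neq0$.
\medskip

\noindent
This condition says that $\Delta\neq0$ and $j'\neq0$. It implies $AB\neq0$.

\begin{lem}\label{lem:deg}
The closed subset of $S_d$ on which {\bf (SJ)} fails has dimension at most
$6d+2$. If $k=\F_q$, it has at most $2q^{6d+2}$ rational points.
\end{lem}

\begin{proof}
The pairs with $A=0$ form an affine space of dimension $6d+1$. For fixed
$A\neq0$, the equation $3BA'=2AB'$ is linear in $B$. The ratio of two non-zero
solutions has derivative zero, so their degrees are congruent modulo $p$. The
space of solutions therefore has dimension at most $6d/p+1\leq 2d+1$.
\end{proof}

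We next set up the differential calculus on the universal Weierstrass cubic
$\cW\subset\PP^2\times\Aff^2_{A,B}$. Everything here is defined over
$\Z[1/6]$.

\begin{enumerate}
\item The threefold $\cW$ is smooth. The complement of the zero section $O$ is
the affine space $\Aff^3$ with coordinates $x,y,A$, on which
$B=y^2-x^3-Ax$. The group $\mathbb{G}_m$ acts with weights $2,3,4,6$ on
$x,y,A,B$. The form
\[
dx\wedge dy\wedge dA=-\frac{dx}{2y}\wedge dA\wedge dB
\]
has weight $9$ and generates the canonical bundle on all of $\cW$.

\item We use three vector fields on $\Aff^3$ which go back to Frobenius and
Stickelberger \cite{FS}:
\begin{align*}
\vE&=2x\,\partial_x+3y\,\partial_y+4A\,\partial_A,\\
\vT&=2y\,\partial_x+(3x^2+A)\,\partial_y,\\
\vD&=(2x^2+\tfrac43A)\,\partial_x+3xy\,\partial_y+6B\,\partial_A .
\end{align*}
Direct calculation gives $\vE B=6B$, $\vT B=0$, $\vD B=-\frac43A^2$ and
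\[
[\vE,\vT]=\vT,\qquad[\vE,\vD]=2\vD,\qquad[\vT,\vD]=x\vT .
\]
The determinant of the three fields is $-\frac43\Delta$.

\item Let $\epsilon,\beta,\kappa$ be the $1$-forms dual to $\vE,\vT,\vD$, and
put $\gamma=x\beta+y\kappa$. Then
\[
\epsilon=\frac{d\Delta}{12\Delta},\qquad
\kappa=\frac{9B\,dA-6A\,dB}{2\Delta},
\]
and the brackets give
\begin{equation}\label{eq:structure}
d\kappa=-2\,\epsilon\wedge\kappa,\qquad
d\beta=-\epsilon\wedge\beta-x\,\beta\wedge\kappa .
\end{equation}
A subscript $0$ will denote multiplication by $\Delta$. By Cramer's rule,
$\epsilon_0,\beta_0,\kappa_0,\gamma_0$ are regular on $\Aff^3$.

\item Let $K$ be a field with a derivation $\partial$, and let
$f=(x,y,A)\in\Aff^3(K)$ have $\Delta\neq0$. For a form $\theta$, we write
$\theta(\partial)$ for the value of $f^*\theta$ on $\partial$. If
$\kappa(\partial)\neq0$, we put
\begin{equation}\label{eq:manin}
z=\frac{\beta(\partial)}{\kappa(\partial)},\quad
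\phi(\partial)=\gamma(\partial)+\partial z-z\,\epsilon(\partial),\quad
M(\partial)=\kappa_0(\partial)^2\phi(\partial).
\end{equation}
This is Manin's operator, up to normalization.

\item Replace $f$ by $(\lambda^2x,\lambda^3y,\lambda^4A)$ with
$\lambda\in K^\times$. Then $\epsilon$ becomes $\epsilon+d\lambda/\lambda$,
and $\beta,\kappa,\gamma,z$ are multiplied by
$\lambda^{-1},\lambda^{-2},\lambda,\lambda$. Hence
\begin{equation}\label{eq:weights}
\phi(\partial),\ \kappa_0(\partial),\ M(\partial)
\quad\text{are multiplied by}\quad\lambda,\ \lambda^{10},\ \lambda^{21}.
\end{equation}
\end{enumerate}

The first property of $M$ is that it has no poles, whatever the type of
reduction.

\begin{lem}\label{lem:regular}
Let $R\subset K$ be a discrete valuation ring with fraction field $K$ and
maximal ideal $\mathfrak m$. Suppose that $k\subset R$, $A,B\in R$ and
$\partial R\subset R$. Then $M(\partial)\in R$. If moreover
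$\partial\mathfrak m\subset\mathfrak m$ and $x$ has valuation $-2m<0$, then
$M(\partial)\in\mathfrak m^m$.
\end{lem}

\begin{proof}
Consider the symmetric $2$-tensor $\Pi=\Delta(\kappa\gamma-\beta\epsilon)$. We
show that it is regular on $\Aff^3$. It is enough to check this at the generic
point of the integral divisor $\Delta=0$, where $B$ and $y$ are units. The
identities
\[
dA=4A\epsilon+6B\kappa,\qquad
dx=2x\epsilon+2y\beta+(2x^2+\tfrac43A)\kappa
\]
show that, modulo regular forms, $\kappa,\beta,\gamma$ are equal there to
$r_\kappa\epsilon,r_\beta\epsilon,r_\gamma\epsilon$, where
\[
r_\kappa=-\frac{2A}{3B},\quad
r_\beta=-\frac{2x+(2x^2+\frac43A)r_\kappa}{2y},\quad
r_\gamma=xr_\beta+yr_\kappa .
\]
On the divisor we can write $A=-3c^2$, $B=2c^3$ and $y=(x-c)w$, with
$w^2=x+2c$. This gives $r_\kappa=1/c$, $r_\beta=-w/c$ and $r_\gamma=-w$. Thus
$r_\kappa r_\gamma-r_\beta$ vanishes on the divisor, so
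$\kappa\gamma-\beta\epsilon$ has at most a simple pole. Hence $\Pi$ is regular.

With all tensors evaluated on $\partial$, the definition \eqref{eq:manin}
reads
\begin{equation}\label{eq:poly}
M=\kappa_0\,\partial(\beta_0)-\beta_0\,\partial(\kappa_0)+\kappa_0\,\Pi .
\end{equation}
This proves the lemma when $x,y\in R$.

In the remaining case the point reduces to $O$. Near $O$, the function $v=x/y$
is an equation of $O$, and $v^2x$ and $v^3y$ are units. Put $h=y/x$ and
\[
\tilde\beta=\beta+h\kappa,\qquad\tilde\gamma=\gamma-dh+h\epsilon,\qquad
\tilde\Pi=\Delta(\kappa\tilde\gamma-\tilde\beta\epsilon)=\Pi-\kappa_0\,dh .
\]
Replacing $\beta,\gamma$ by $\tilde\beta,\tilde\gamma$ in \eqref{eq:manin}
replaces $z$ by $z+h$ and leaves $\phi$ unchanged. So \eqref{eq:poly} also
holds with $\tilde\beta_0$ and $\tilde\Pi$.

We have $\vE h=h$, $\vT h=x-\rho$ and $\vD h=y-4Ay/(3x^2)$, where
$\rho=A/x+2B/x^2$. Put $\sigma=4Ay/(3x^2)-\rho h$. Near $O$, both $\rho$ and
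$\sigma$ are regular and divisible by $v$. Since $\gamma=x\tilde\beta$, we
find
\[
\tilde\gamma=\rho\tilde\beta+\sigma\kappa,\qquad
v^2(x-\rho)\,\tilde\beta=-dv-v\epsilon+v^2\sigma\kappa .
\]
The factor $v^2(x-\rho)$ is a unit. Hence $\tilde\beta_0$ and $\tilde\gamma_0$
lie in $\cI=\cO_{\cW}\,dv+v\,\Omega^1_{\cW}$, and $\Delta\tilde\Pi$ lies in
$\cI\cdot\Omega^1_{\cW}$.

On a neighbourhood of $O$, the tensor $\tilde\Pi$ is therefore regular outside
$O\cap\{\Delta=0\}$, which has codimension two. So it is regular. Its
pull-back to $O$ is zero, and thus $\tilde\Pi\in\cI\cdot\Omega^1_{\cW}$.

It follows that $M(\partial)\in R$. Under the additional hypotheses,
$v\in\mathfrak m^m$ and $\partial$ preserves $\mathfrak m^m$. Then every form
in $\cI$ takes a value in $\mathfrak m^m$, and so does each term of
\eqref{eq:poly}.
\end{proof}

The second property is the descent statement. It is a variant of results of
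\cite{Vo} and \cite{BV}, and we include a proof for our normalization.

\begin{prop}\label{prop:descent}
Let $K=k(t)$, let $s\in S_d(k)$ satisfy {\bf (SJ)}, and put $E=E_s$. Then
$E(K^{\rm sep})[p]=0$. A non-zero point $P\in E(K)$ has $M(\partial_t)=0$ if
and only if $P\in pE(K)$.
\end{prop}

\begin{proof}
We use the Tate curve \cite[Chapter V]{Si2} in the form
\[
Y^2=X^3+A(Q)X+B(Q),\qquad A(Q)=-E_4/48,\quad B(Q)=E_6/864,
\]
where $E_2,E_4,E_6$ denote the normalized Eisenstein series. Here $X(u,Q)$ is
Tate's series plus $1/12$, and $Y=\frac12\theta_uX$. We write
$\theta_u=u\,\partial/\partial u$ and $\theta_Q=Q\,\partial/\partial Q$.

\begin{claim}\label{claim:tate}
Let $K'$ be a field of Laurent series over a perfect field of characteristic
$p$, and let $\partial$ be a continuous derivation of $K'$. Let $u,Q\in K'$
satisfy $0<|Q|<|u|\leq1$, $u\neq1$ and $\partial Q\neq0$. Then the point
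$(X,Y,A)(u,Q)$ has
\[
\phi(\partial)=\partial r,\qquad\text{where }
r=\frac{\partial u/u}{\partial Q/Q}.
\]
\end{claim}

We first deduce the proposition. The function $j$ is not constant, so it has a
pole. Over an extension $K'$ of degree at most two of the completion of $K$ at
this pole, $E$ is a rescaling of a Tate curve. Condition {\bf (SJ)} gives
$\partial_tQ\neq0$. So $Q$ is not a $p$-th power in any separable algebraic
extension of $K'$, and hence $E(K^{\rm sep})[p]=0$.

Let $u$ represent $P$ in $E(K')=K'^\times/Q^{\Z}$. By \eqref{eq:weights} and
the claim, $M(\partial_t)=0$ if and only if $r\in K'^p$. If $P\in pE(K)$, then
$u\in Q^{\Z}(K'^{\times})^p$ and $r\in\F_p$.

Conversely, suppose that $r\in K'^p$. The Cartier operator fixes logarithmic
forms. Applied to $du/u=r\,dQ/Q$, it gives $r^{1/p}=r$. Thus $r$ is the class
of an integer $n$, and $uQ^{-n}$ is a $p$-th power. So $P=pP_1$ with
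$P_1\in E(K')$. The extension $K(P_1)/K$ is finite. It is separable, because
$t$ is not a $p$-th power in $K'$. Since $E(K^{\rm sep})[p]=0$, the point $P_1$
is fixed by the Galois group. Hence $P\in pE(K)$.

It remains to prove Claim \ref{claim:tate}. We compute in
$\Z[1/6][u^{\pm1},(1-u)^{-1}]((Q))$. Put $\eta=E_2/12$. Ramanujan's identities
read
\[
\theta_Q\Delta=12\eta\Delta,\qquad\theta_QA=4\eta A+6B,\qquad
\theta_Q\eta=\eta^2+A/3 .
\]
The derivation $\theta_u$ acts on $(X,Y,A)$ as $\vT$. Therefore
\[
\kappa=\frac{dQ}{Q},\qquad\epsilon=\eta\,\frac{dQ}{Q},\qquad
\beta=\frac{du}{u}+Z\,\frac{dQ}{Q},
\]
where $Z=\beta(\theta_Q)$. The form $\beta$ is odd under $y\mapsto-y$, so $Z$
is odd under $u\mapsto u^{-1}$. The second equation of \eqref{eq:structure}
gives $\theta_uZ=\eta-X$. It follows that
\[
dZ+\gamma-\eta\beta=W\,\frac{dQ}{Q},\qquad W=\theta_QZ+(X-\eta)Z+Y .
\]
We have $\theta_QX=2X\eta+2YZ+2X^2+\frac43A$, and hence
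\[
\theta_uW=\theta_Q(\eta-X)+2YZ-(X-\eta)^2+3X^2+A=0 .
\]
Thus $W$ is independent of $u$. Being odd, it is zero.

All the series involved are polynomials in $\Delta^{-1}$ and in derivatives of
$X$ and of the Eisenstein series. They converge at the point of the claim, and
the identities specialize to $K'$. There $z=r+Z$ and
$z\,\epsilon(\partial)=\eta\,\beta(\partial)$. So
\[
\phi(\partial)=\partial r+(dZ+\gamma-\eta\beta)(\partial)=\partial r .
\]
This proves the claim, and with it the proposition.
\end{proof}

We now turn to families. Glue two copies of $\cW$, over the two standard
charts of $\PP^1$, by the action of $t^{-d}\in\mathbb G_m$. This gives a smooth
quasi-projective fibration $\cW_d\to\PP^1$. Its sections are the triples
$(A,B,P)$, where $(A,B)\in S_d$ and $P$ is a section of the Weierstrass model.
Let $\cH_d$ be the scheme of these sections.

For a section defined over a field $L$, let $\cT$ be the pull-back to $\PP^1_L$
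of the relative tangent bundle of $\cW_d$. It has rank $3$. It has degree $9d$,
because the volume form has weight $9$. Thus $\chi(\cT)=9d+3$.

By Proposition \ref{prop:descent}, $\cH_d^\circ$ is the open subscheme of
$\cH_d$ defined by {\bf (SJ)} and the following condition.

\medskip
\noindent{\bf (ND)} $P\neq O$ and $M(\partial_t)\neq0$.
\medskip

All our theorems rest on the next estimate.

\begin{prop}\label{prop:dim}
Let $(A,B,P)$ be a point of the scheme $\cH_d^\circ$. Let $L$ be its residue
field, let $N$ be the transcendence degree of $L/k$, and put $m=m(P)$. Then
$m\leq21d$, and at least one of the following holds:
\begin{enumerate}
\item $H^1(\PP^1_L,\cT)=0$ and $N\leq9d+3-m$;
\item $N\leq\frac{17}{2}d+2-\frac m6$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $K=L(t)$ and $f=(x,y,A)\in\Aff^3(K)$. Let $\cD=\mathrm{Der}_k(L)$. It has
dimension $N$ over $L$, since $k$ is perfect. We extend its elements to $K$ by
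$\partial t=0$, and we put $\cD^+=\cD\oplus L\,\partial_t$. Then $\cD^+$ spans
$\mathrm{Der}_k(K)$ over $K$.

The field $L$ is generated by the coefficients of $A$, $B$, $x$ and $y$, where
$x$ and $y$ are written in lowest terms with monic denominators. A derivation
in $\cD$ which kills such a fraction kills its coefficients. Indeed, the
denominator then divides its own derivative, which has smaller degree. So
$\partial\mapsto\partial f$ is injective on $\cD$.

Every $\partial\in\cD^+$ preserves all the local rings of $\PP^1_L$, and also
the maximal ideal at $\infty$. Clearly $\kappa_0(\partial)\in H^0(\cO(10d))$.
We apply Lemma \ref{lem:regular} on both charts, using \eqref{eq:weights} with
$\lambda=t^{-d}$. Whenever $\kappa_0(\partial)\neq0$, it gives
\begin{equation}\label{eq:section}
M(\partial)\in H^0\bigl(\cO(21d)(-m\cdot\infty)\bigr).
\end{equation}
Since $M(\partial_t)\neq0$, we obtain $m\leq21d$. We now distinguish two
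cases.

\smallskip
\emph{Case 1: $f^*(\beta\wedge\kappa)\neq0$ in $\Omega^2_{K/k}$.}
If $m=0$, put $\cT'=\cT$. If $m>0$, let $v$ be the equation of $O$ used above,
taken in the chart at $\infty$. Let $\cT'\subset\cT$ be the subsheaf on which
$dv$ vanishes to order at least $m$ at $\infty$. In both cases
$\deg\cT'=9d-m$.

The vector $\vE$ and the vectors $\partial f$ with $\partial\in\cD^+$ are
global sections of $\cT'$. To check this at $\infty$, let $\tilde f$ be the
rescaling of $f$ by $t^{-d}$. In that chart $\partial f$ becomes
$\partial\tilde f+d\,t^{-1}(\partial t)\,\vE$, which is regular. Moreover
$\vE v=-v$, and $\partial$ does not lower orders of vanishing at $\infty$.

Since $\epsilon,\beta,\kappa$ is the frame dual to $\vE,\vT,\vD$, the
hypothesis of Case 1 says that these sections span the generic fibre of
$\cT'$. Hence $\cT'$ is a sum of line bundles of non-negative degree.
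Therefore $H^1(\cT')=H^1(\cT)=0$, and
\[
N\leq h^0(\cT')=9d+3-m .
\]

\emph{Case 2: $f^*(\beta\wedge\kappa)=0$.}
We omit $f^*$ from the notation. As $\kappa\neq0$, there is a single function
$z\in K$ with $\beta=z\kappa$. Differentiating this relation and using
\eqref{eq:structure}, we get $(dz-z\epsilon)\wedge\kappa=0$. Also
$\gamma\wedge\kappa=0$. Hence
\[
\gamma+dz-z\epsilon=\mu\,\kappa_0
\]
for some $\mu\in K$. It follows that
\[
M(\partial)=\mu\,\kappa_0(\partial)^3
\]
for every $\partial\in\cD^+$ with $\kappa_0(\partial)\neq0$. By {\bf (ND)},
$\mu$ is a non-zero rational section of $\cO(-9d)$.

Let $D$ be the greatest common divisor of the sections $\kappa_0(\partial)$,
$\partial\in\cD^+$, of $\cO(10d)$. At each closed point of $\PP^1_L$, choose
$\partial$ so that $\kappa_0(\partial)$ has the smallest possible order. Then
\eqref{eq:section} gives $\mathrm{div}(\mu)\geq m\cdot\infty-3D$. Taking
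degrees,
\begin{equation}\label{eq:D}
\deg D\geq3d+m/3 .
\end{equation}

If $\partial\in\cD$ kills $A$ and $B$, then
$\epsilon(\partial)=\kappa(\partial)=0$. Then also $\beta(\partial)=0$, so
$\partial f=0$ and $\partial=0$. Thus
$\partial\mapsto(\partial A,\partial B)$ is injective on $\cD$. In particular,
$L$ is algebraic over the field generated by the coefficients of $A$ and $B$.

Let $g$ be the degree of the greatest common divisor of the binary forms $A$
and $B$. The pairs of forms $(\dot A,\dot B)$ of degrees $(4d,6d)$ with
$3B\dot A=2A\dot B$ make up a space of dimension $g+1$. This bounds the kernel
of $\kappa_0\colon\cD\to H^0(\cO(10d)(-D))$, so
\[
N\leq10d+2-\deg D+g .
\]
On the other hand, the pairs with a common factor of degree $g$ form a
subvariety of $S_d$ of dimension at most $g+(4d-g+1)+(6d-g+1)$. Hence
\[
N\leq10d+2-g .
\]
Averaging the two inequalities gives $N\leq10d+2-\frac12\deg D$. With
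\eqref{eq:D}, this is (2).
\end{proof}

Before concluding, we recall two standard results.
\begin{enumerate}
\item[(a)] If $\Omega$ is algebraically closed or finite, a non-constant
elliptic curve over $\Omega(t)$ has a finitely generated group of rational
points \cite{LN}. The curve $E_s$ is non-constant if $s$ is minimal or
satisfies {\bf (SJ)}.
\item[(b)] At a geometric point, the completed local ring of $\cH_d$ is a
quotient of a power series ring in $h^0(\cT)$ variables by an ideal with at
most $h^1(\cT)$ generators \cite[\S I.2]{Ko}. In particular, every component
of $\cH_d$ has dimension at least $9d+3$.
\end{enumerate}

\begin{proof}[Proof of Theorem $\ref{thm:NL}$]
Let $s\in\NL_d$ and $\Omega=\overline{k(s)}$. For (1), we must show that
$k(s)/k$ has transcendence degree at most $9d+3$. By Lemma \ref{lem:deg} we may
assume {\bf (SJ)}. The group $E_s(\Omega(t))$ is infinite and finitely
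generated, so it contains a point $P$ which is not divisible by $p$. By
Proposition \ref{prop:descent} over $\Omega$, the triple $(A,B,P)$ gives a
point of $\cH_d^\circ$ above $s$. Proposition \ref{prop:dim} gives the bound.

For (2), let $s$ be minimal and let $P$ have infinite order. Choose a component
of $\cH_d$ through $(s,P)$, with generic point $(s_1,P_1)$. The pair $s_1$ is
minimal. The point $P_1$ has infinite order, since a relation $nP_1=O$ would
specialize to $nP=O$. So $s_1\in\NL_d$. By (a), applied over an uncountable
field, the fibre of $\cH_d$ above $s_1$ has dimension zero. By (b), the closure
of $s_1$ has dimension at least $9d+3$. Equality holds by (1).

For (3), Proposition \ref{prop:dim} and (b) show that $\cH_d^\circ$ is a local
complete intersection of pure dimension $9d+3$. They also show that it is
smooth at every point whose closure has dimension greater than
$\frac{17}2d+2$. So the singular locus has codimension at least $d/2+1$, and
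hence at least $2$. Normality follows from Serre's criterion.
\end{proof}

\section{Heights of points of $E_s(\F_q(t))$}\label{sec:height}

From now on $k=\F_q$. Two lemmas turn Proposition \ref{prop:dim} into a count
of curves.

\begin{lem}\label{lem:bezout}
Let $V\subset\Aff^n_{\F_q}$ be defined by $r$ equations of degree at most
$\delta$. If $V^\circ\subset V$ is an open subset of dimension at most $N$,
then $\#V^\circ(\F_q)\leq\delta^rq^N$.
\end{lem}

\begin{proof}
The degrees of the geometric irreducible components of $V$ have sum at most
$\delta^r$ \cite[Example 12.3.1]{Fu}. An irreducible affine variety $V_1$ over
$\overline{\F}_q$ contains at most $\deg(V_1)\,q^{\dim V_1}$ points of
$\F_q^n$ \cite[Lemma 2.1]{CM}. Apply this to the components which meet
$V^\circ$.
\end{proof}

\begin{lem}\label{lem:divide}
Let $s\in S_d(\F_q)$ satisfy {\bf (SJ)}, and let $P\in E_s(\F_q(t))$ be
non-zero.
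\begin{enumerate}
\item If $P$ is torsion, then $(P\cdot O)=0$.
\item Otherwise, there is a point $P_1\in E_s(\F_q(t))$ satisfying {\bf (ND)}
whose intersection number with $O$ at each place is at most that of $P$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a place. For any integral Weierstrass equation, the points which meet $O$
there to order at least $n\geq1$ form a subgroup of the group of points of the
formal group. This group has no torsion of order prime to $p$
\cite[Chapters IV and VII]{Si1}. There is no $p$-torsion either, by Proposition
\ref{prop:descent}. This gives (1).

For (2), finite generation allows us to write $P=p^aP_1$ with $P_1$ not
divisible by $p$. This point satisfies {\bf (ND)} by Proposition
\ref{prop:descent}. The inequalities follow from the subgroup property.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:height}$]
At most $2q^{6d+2}$ pairs fail {\bf (SJ)}. A point with $(P\cdot O)=0$ has
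polynomial coordinates with $\deg x\leq2d$ and $\deg y\leq3d$. Since $(x,y,A)$
determines $B$, at most $q^{9d+3}$ pairs have such a point. By Lemma
\ref{lem:divide}, each remaining pair to be counted has a point satisfying
{\bf (ND)} and $(P\cdot O)\leq h$.

For $0\leq n\leq h$, consider the variety of $(A,B,X,Y,e)$ such that
\[
Y^2=X^3+AXe^4+Be^6 ,
\]
where $(A,B)\in S_d$, $\deg X\leq2d+2h$, $\deg Y\leq3d+3h$, and $e$ is monic of
degree $n$. It is defined by $6d+6h+1$ equations of degree at most $7$. The
conditions $\gcd(X,e)=1$, {\bf (SJ)} and {\bf (ND)} define an open subset which
maps injectively to $\cH_d^\circ$. This subset has dimension at most $9d+3$.
By Lemma \ref{lem:bezout}, it has at most $7^{6d+6h+1}q^{9d+3}$ rational
points. Adding the contributions proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:lang}$]
The pairs with $A$ a squarefree binary form satisfy the local minimality
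conditions. So the minimal pairs are a positive proportion of the $q^{10d+2}$
elements of $S_d(\F_q)$. By Theorem \ref{thm:height}, all but an exponentially
small proportion of them have $(P\cdot O)>\lambda d$ for every non-zero $P$.

Shioda's formula \cite[Theorem 8.6]{Sh} reads
\[
\langle P,P\rangle=2d+2(P\cdot O)-\sum_v\mathrm{contr}_v(P),
\]
where $v$ runs over geometric points. The table of local terms in \cite{Sh}
shows that $\mathrm{contr}_v(P)\leq\frac14\mathrm{ord}_v\Delta$. Their sum is
thus at most $3d$, and the corollary follows.
\end{proof}

\section{A result over the polynomial ring $\F_q[t]$}\label{sec:int}

It remains to prove Theorem \ref{thm:int}. For $m\geq0$, let $I(m)$ be the set
of $(A,B,x,y)\in S_d(\F_q)\times\F_q[t]^2$ such that $P=(x,y)$ lies on
$y^2=x^3+Ax+B$ and $m(P)=m$. If $m>0$, then $\deg x=2d+2m$ and $\deg y=3d+3m$.
We first count the small points exactly.

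\begin{lem}\label{lem:small}
We have $\#I(0)=q^{9d+3}$, and $\#I(m)=(q-1)q^{9d+2-m}$ for $1\leq m\leq2d$.
\end{lem}

\begin{proof}
For $m=0$, the polynomials $x,y,A$ of degrees at most $2d,3d,4d$ are arbitrary,
and they determine $B$.

Let $1\leq m\leq2d$ and $\deg x=2d+2m$. By division with remainder, the map
$(A,B)\mapsto Ax+B$ sends $S_d(\F_q)$ onto the polynomials of degree at most
$6d+2m$. Its fibres therefore have $q^{4d-2m+1}$ elements. So we must count the
pairs $(x,y)$ with $\deg(y^2-x^3)\leq6d+2m$.

There are $(q-1)q^{2d+2m}$ ways to choose $x$ together with a square root
$\xi\in\F_q((t^{-1}))$ of $x^3$. If $y$ has the same leading term as $\xi$, the
condition becomes $\deg(y-\xi)\leq3d-m$. This has $q^{3d-m+1}$ polynomial
solutions. The product of the three numbers is the stated value.
\end{proof}

Next we show that two small points rarely lie on the same curve.

\begin{lem}\label{lem:pairs}
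Let $J(n)$ be the number of $(A,B,P_1,P_2)$ such that $P_i=(x_i,y_i)$ are
integral points with $m(P_i)\leq n$ and $x_1\neq x_2$. Then
\[
J(n)\leq(2d+2n+1)^2q^{8d+8n+4}.
\]
\end{lem}

\begin{proof}
Put $a=2d+2n$ and $b=3d+3n$. The two points determine $(A,B)$. Since $x_1-x_2$
divides $y_1^2-y_2^2$, we can write $x_1-x_2=g_1g_2$ with $g_1$ monic,
$g_1\mid y_1-y_2$ and $g_2\mid y_1+y_2$.

There are $q^{a+1}$ choices of $x_1$. For each $0\leq i\leq a$, there are at
most $(i+1)q^{i+1}$ pairs $(g_1,g_2)$ with $\deg g_1g_2=i$. Each of them allows
$q^{2b+2-i}$ pairs $(y_1,y_2)$. Summing over $i$ gives
$J(n)\leq(a+1)^2q^{a+2b+4}$.
\end{proof}

The large points are controlled by the results of \S\ref{sec:NL}.

\begin{lem}\label{lem:large}
Suppose that $q\geq3^{33}$. The number of elements of $\bigcup_{m>2d}I(m)$
which satisfy {\bf (SJ)} and {\bf (ND)} is at most $19d\,q^{97d/11+3}$.
\end{lem}

\begin{proof}
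By Proposition \ref{prop:dim}, only $m\leq21d$ can occur. Fix $m$ with
$2d<m\leq21d$. Consider the triples $(x,y,A)$ of degrees at most $2d+2m$,
$3d+3m$ and $4d$. The condition $\deg(y^2-x^3-Ax)\leq6d$ consists of $6m$
equations of degree at most $3$.

The conditions $\deg x=2d+2m$, {\bf (SJ)} and {\bf (ND)} define an open subset
of this variety. By Proposition \ref{prop:dim}, its dimension is at most
\[
\max\Bigl\{9d+3-m,\ \frac{17d}2+2-\frac m6\Bigr\}
\leq\frac{17d}2+3-\frac m6 .
\]
We have $3^{6m}\leq q^{2m/11}$. So Lemma \ref{lem:bezout} bounds the number of
its rational points by
\[
q^{17d/2+3+m/66}\leq q^{97d/11+3}.
\]
There are $19d$ values of $m$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:int}$]
Put $n=\lfloor d/9\rfloor$. For $s\in S_d(\F_q)$, let $\nu(s)$ be the number of
distinct $x$-coordinates of integral points on $E_s$ with $m(P)\leq n$. An
integral point with $y=0$ has $m(P)=0$, and there are $q^{6d+2}$ such
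quadruples $(A,B,x,0)$. By Lemma \ref{lem:small},
\[
\sum_s\nu(s)=\frac12\sum_{m\leq n}\#I(m)+O_q(q^{6d})
=\frac{q+1}2\,q^{9d+2}+O_q(q^{80d/9}).
\]
By Lemma \ref{lem:pairs},
\[
0\leq\sum_s\nu(s)-\#\{s:\nu(s)>0\}\leq J(n)=O_q(d^2q^{80d/9}).
\]
Thus the pairs with $\nu(s)>0$ already give the stated asymptotic formula.

Finally, let $s$ have an integral point and $\nu(s)=0$. By Lemma \ref{lem:deg},
we may assume {\bf (SJ)} after discarding $O_q(q^{6d})$ pairs. By Lemma
\ref{lem:divide}, the point is not torsion, and $E_s$ has an integral point
$P_1$ which satisfies {\bf (ND)}. Necessarily $m(P_1)>n$. The range
$n<m(P_1)\leq2d$ accounts for $O_q(q^{80d/9})$ pairs, by Lemma
\ref{lem:small}. So does the range $m(P_1)>2d$, by Lemma \ref{lem:large} and
the inequality $97/11<80/9$. The theorem follows.
\end{proof}

\end{document}
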